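\documentclass{amsart}
\usepackage[left=1.25in,right=1.25in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\numberwithin{equation}{section}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lm}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Def}[Thm]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cK}{\mathcal K}
\newcommand{\bx}{\mathbf x}
\newcommand{\by}{\mathbf y}
\newcommand{\ba}{\mathbf a}
\newcommand{\be}{\mathbf e}
\newcommand{\bu}{\mathbf u}
\newcommand{\bc}{\mathbf c}
\newcommand{\bw}{\mathbf w}
\newcommand{\bp}{\mathbf p}
\newcommand{\dt}{\delta}
\newcommand{\eps}{\epsilon}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\sgn}{sgn}

\title[Noncollision singularities]{Noncollision Singularities through Parabolic Lagrange Encounters}
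\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give a short proof of the theorem of Gerver, Huang and Xue on noncollision singularities with unbounded acceleration rate in the planar four-body problem with masses $(m_1,m_2,1,1)$. It covers a residual set of full measure of pairs $(m_1,m_2)\in(0,\infty)^2$, and this set contains $(1,1)$. At each close encounter the triple makes one turn along a parabolic Lagrange solution, and all encounters are joined by a single fixed point argument. The proof uses no derivative estimates for Poincar\'e maps and no computer calculation.
\end{abstract}

\maketitle

\section{Introduction}

A solution of the Newtonian $N$-body problem has a noncollision singularity if it ceases to exist at a finite time without the positions having a limit. Gerver, Huang and Xue \cite{GHX} constructed such solutions for four bodies of comparable masses in the plane, with speeds that are multiplied by larger and larger factors. In this paper we prove their theorem by a shorter route and for a larger set of masses.

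\subsection{Statements of results}
The model is that of \cite{GHX}. Two bodies $Q_1$ and $Q_2$ recede in opposite directions. A binary $Q_3$-$Q_4$ of unit masses shuttles between them, oscillating almost perpendicularly to its path. At each end of the path it nearly has a triple collision, from which it returns much tighter and much faster.

\begin{Thm}\label{ThmMain}
There is a residual set $\mathscr R\subset(0,\infty)^2$ of full Lebesgue measure, with $(1,1)\in\mathscr R$, for which the following holds. If $(m_1,m_2)\in\mathscr R$ and $m_3=m_4=1$, then the planar four-body problem has a collision-free solution on a finite interval $[0,t_*)$ such that
\[
\limsup_{t\to t_*}|Q_k(t)|=\infty,\qquad k=1,2,3,4.
\]
Moreover, the mass center of the binary visits the unit disc infinitely often, and if $t_n$ is a time during the $n$-th visit, then
\[
\frac{|\dot Q_3(t_{n+1})+\dot Q_4(t_{n+1})|}{|\dot Q_3(t_n)+\dot Q_4(t_n)|}\to\infty .
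\]
\end{Thm}

The main theorem of \cite{GHX}, Theorem 1.2 there, gives this conclusion on a residual subset of an open set $\mathscr M\subset(b_1,\infty)^2$, where $b_1\simeq0.379$. It follows from Theorem \ref{ThmMain} by taking $\mathscr R\cap\mathscr M$. We neither use nor reprove the companion theorem of \cite{GHX} on the isosceles four-body problem. Our orbits are not perturbations of the orbits in that theorem.

\subsection{Backgrounds and perspectives}
Painlev\'e asked whether noncollision singularities exist. Mather and McGehee \cite{MM} used near triple collisions to send four collinear bodies to infinity in finite time, allowing binary collisions. Collision-free examples were found by Xia \cite{Xi} for five bodies in space, by Gerver \cite{G} for many bodies in the plane, and by Xue \cite{X} for four bodies, two of them very light.

The closest work to ours is \cite{GHX}. From it we take the model, the rescaling after each encounter, and the use of two guiding isosceles orbits $\gamma_I,\gamma_O$ with a prescribed partition of energy. We also take its plan of checking nondegeneracy at equal masses and spreading it by analyticity. The proof in \cite{GHX} follows an unstable branch on the isosceles collision manifold, known from the numerical work in \cite{SM}. It then builds invariant cones from the derivatives of local and global Poincar\'e maps and checks transversality by computer. Three changes remove these steps.

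First, the triple keeps a tiny angular momentum. The collapsing equilateral triangle then makes a full turn and expands again with its former orientation. The binary is sent back the way it came, whatever the masses. Arrival and departure are described by the same family of isosceles orbits, run in opposite directions.

Second, we prescribe the number of oscillations of the binary in each flight and solve all matching conditions at once. If these numbers grow fast, the conditions converge uniformly to eight explicit equations. Uniform convergence is all that the Schauder--Tychonoff theorem requires.

Third, the total angular momentum is nonzero. This forces a deviation from isosceles symmetry whose leading term solves a linear equation, and that term excludes binary collisions.

Several tools come from elsewhere. The blowup is a variant of McGehee's \cite{Mc}. Passing triple collision along a Lagrange homographic solution is the idea behind Moeckel's chaotic orbits \cite{Mo1}; see also \cite{W,MoMo}. The encounter is posed as a boundary value problem in the manner of Shilnikov \cite{Sh}. The positivity argument in Lemma \ref{LmLinear} is a linearized relative of the splitting of the three-body action into Kepler actions \cite{V}. Connections from triple collision to infinity like those of Section \ref{SIso} are studied for positive energy in \cite{Mo2}. Appendix \ref{SAnalytic} uses integration along complex rays, as is customary for inner equations \cite{B}.

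Section \ref{SCoord} sets up coordinates and Section \ref{SIso} describes the guiding orbits. Section \ref{SMain} deduces Theorem \ref{ThmMain} from three propositions, which are proved in Sections \ref{SLocal}, \ref{SGlobal} and \ref{STrans}. The two appendices contain an estimate for equal masses and a lemma on analyticity.

\section{The coordinates}\label{SCoord}

We identify the plane with $\C$, write $z_1\times z_2=\im(\bar z_1z_2)$, and fix the center of mass at the origin. To scale a solution by $\lambda$ means to replace $Q(t)$ by $\lambda Q(\lambda^{-3/2}t)$.

\subsection{The Jacobi coordinates}
Fix $j\in\{1,2\}$. We call $Q_j$-$Q_3$-$Q_4$ the \emph{triple} and $Q_{3-j}$ the \emph{far body}. A tilde marks the corresponding object for the other value of $j$. Put
\[
m=m_j,\qquad M=m+2,\qquad \mu=\frac mM,\qquad \nu=\frac{\tilde mM}{M+\tilde m}=\frac{2\tilde\mu}{1-\mu\tilde\mu},
\]
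\[
B=\tfrac12(Q_3+Q_4),\quad z=(-1)^j(Q_4-Q_3),\quad R=B-Q_j,\quad Y=Q_{3-j}-(B-\mu R).
\]
The two systems are related by
\begin{equation}\label{EqLR}
\tilde z=-z,\qquad \tilde R=\mu R-Y,\qquad \tilde Y=\tilde\mu\tilde R-R .
\end{equation}
Let $\rho_\pm=|R\pm z/2|$ and $U=1/|z|+m/\rho_++m/\rho_-$. The energy of the triple and twice its angular momentum are
\[
E=\tfrac14|\dot z|^2+\mu|\dot R|^2-U,\qquad \ell=z\times\dot z+4\mu R\times\dot R .
\]
If $U_{\rm far}>0$ collects the potential terms that involve the far body, the total energy and angular momentum are
\begin{equation}\label{EqHJ}
H=E+\tfrac12\nu|\dot Y|^2-U_{\rm far},\qquad J=\tfrac12\ell+\nu\,Y\times\dot Y .
\end{equation}

\subsection{The elements of the binary}
Write $R=xe^{i\phi}$ and $z=iye^{i(\phi+\theta)}$ with $x,y\ge0$, so that $\theta=0$ is an isosceles shape. The binary obeys $\ddot z=-2z/y^3+F$, where $F$ is the perturbing force. Define
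\[
\cE=\tfrac12|\dot z|^2-\frac2y,\qquad h=z\times\dot z,\qquad \ba=\frac zy+\frac i2h\dot z=ie^{i\phi}(g_0+ig).
\]
The vector $\ba$ points to the apocenter, and
\[
|\ba|^2=1+\tfrac12\cE h^2,\qquad \dot\cE=\dot z\cdot F,\qquad \dot h=z\times F,\qquad \dot\ba=\tfrac i2(\dot h\dot z+hF).
\]
We use the regularization of Levi-Civita \cite{LC}. In the time $\int dt/y$ the flow extends analytically through collisions of $Q_3$ and $Q_4$, as long as the other distances are positive. The functions $z,\cE,h,\ba$ and $z\cdot\dot z$ remain analytic, and $h=0$ at such a collision.

Write $z=ie^{i\phi}(z_1+iz_2)$ and $\dot z=ie^{i\phi}(v_1+iv_2)$. Then $z_2=y(g-\frac12v_1h)$. The body $Q_j$ contributes $-\mathsf Az-\mathsf Bz_2e^{i\phi}$ to $F$, where
\[
\mathsf A=\tfrac m2(\rho_+^{-3}+\rho_-^{-3}),\qquad \mathsf B=mx(\rho_+^{-3}-\rho_-^{-3})/z_2 .
\]
Both coefficients are smooth, and they are $O(x^{-3})$ for bounded $y$ and large $x$. At $\theta=0$ they equal $m/\rho^3$ and $3mx^2/\rho^5$, where $\rho^2=x^2+y^2/4$. With $b=1/(4\mu x^2)$, the three-body problem therefore satisfies the exact equations
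\begin{equation}\label{EqExact}
\dot h=\mathsf Byz_1(g-\tfrac12v_1h),\quad \dot g+g_0\dot\phi=\tfrac12(v_1\dot h-\mathsf Az_1h),\quad \dot\phi=b(\ell-h),\quad \dot\ell=0 .
\end{equation}
We regard \eqref{EqExact} as a linear system for $(g,h,\phi,\ell)$. Its coefficients stay bounded at binary collisions, because $y|\dot z|^2=4+2\cE y$.

\subsection{The blowup coordinates}
Let $X=(z/(i\sqrt2),\sqrt{2\mu}\,R)\in\C^2$, so that $E=\frac12|\dot X|^2-U$. Let $\be\in\R^2$ be the unit vector with positive entries that represents an equilateral triangle. Let $\be^\perp\in\R^2$ be the unit normal pointing to the side $y<\rho$. Put
\[
X=Z(\be+\sigma\be^\perp),\qquad r=|Z|,\qquad \sigma=\sigma_1+i\sigma_2,\qquad \Phi_0=U(\be).
\]
The $k$-th side of the triangle is its value at $\be$ times $Z(1+c_k\sigma)$, for some $c_k\in\C$. Give this side a weight $\pi_k$ proportional to the product of its two masses, with $\sum\pi_k=1$. Lagrange's formula for the moment of inertia reads $1+|\sigma|^2=\sum\pi_k|1+c_k\sigma|^2$. Hence $\sum\pi_kc_k=0$ and $\sum\pi_k|c_k|^2=1$, and
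\[
\frac{rU}{\Phi_0}=\sum\frac{\pi_k}{|1+c_k\sigma|}=1+\tfrac12\,\sigma\cdot(\mathsf D-1)\sigma+O(|\sigma|^3),\qquad \sigma\cdot\mathsf D\sigma=3\sum\pi_k(\re c_k\sigma)^2 .
\]
The real symmetric operator $\mathsf D$ has trace $3$. It is positive definite because a triangle is infinitesimally rigid. The reflection $X\mapsto\bar X$ is a symmetry of the three-body problem, so
\[
\mathsf D=\mathrm{diag}(d_1,d_2),\qquad d_1,d_2>0,\qquad d_1+d_2=3 .
\]

For the moment let a prime denote $(2/\Phi_0)^{1/2}r^{3/2}\,d/dt$. Put $\zeta=Z'/Z$ and $w=\sigma'$. Newton's equations for the triple and the energy relation become
\begin{gather*}
\zeta'+\zeta^2-\tfrac32\zeta\re\zeta=-2+O(|\sigma|^2),\qquad w'+(2\zeta-\tfrac32\re\zeta)w=2\mathsf D\sigma+O(|\sigma|^2),\\
|\zeta|^2+|w+\zeta\sigma|^2=4(rU+rE)/\Phi_0 .
\end{gather*}
Let $\psi=\arg\zeta$. We write $O_2$ for analytic functions of $(\psi,\sigma,w,rE)$ that are $O(|\sigma|^2+|w|^2+r|E|)$. The energy relation gives $|\zeta|=2+O_2$, and then $\psi'=-\sin\psi+O_2$. In terms of
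\[
p=\sqrt r\,e^{i\psi},\qquad \alpha=\arg Z+2\psi
\]
we obtain
\begin{equation}\label{EqBlowup}
p'=|p|(1+O_2),\quad \alpha'=O_2,\quad \sigma'=w,\quad w'=2\mathsf D\sigma-(\cos\psi+4i\sin\psi)w+O_2 .
\end{equation}
The parabolic Lagrange solutions are those with $\sigma=w=E=0$. On them $p$ runs along a horizontal line and $Z=e^{i\alpha}\bar p^{\,2}$ makes one full turn. The reflection conjugates $p,\sigma,w$ and changes the signs of $\alpha,\theta,\phi,h,\ell$.

\section{The isosceles three-body problem}\label{SIso}

From now on the masses lie in a compact interval $I\subset(0,\infty)$ whose interior contains $1$. We fix a number $a>0$ that is sufficiently small in terms of $I$.

\subsection{Orbits from triple collision to infinity}
For real $X$ the equations are
\begin{equation}\label{EqIso}
\ddot x=-\frac{Mx}{\rho^3},\qquad \ddot y=-\frac2{y^2}-\frac{my}{\rho^3},\qquad E=\mu\dot x^2+\frac\cE2-\frac{2m}\rho .
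\end{equation}
Take $\psi=\alpha=0$ in \eqref{EqBlowup} and use $\frac12\log r$ as time. Then $(\sigma,w,rE)\in\R^3$ obeys an autonomous analytic system with linear part
\[
\sigma'=w,\qquad w'=2d_1\sigma-w,\qquad (rE)'=2rE .
\]
The origin is hyperbolic. Its local unstable manifold contains every backward orbit that stays near the origin. It is a graph over $(\sigma,rE)$, analytic in these variables and in $m$.

For $s\in[0,1]$ let $\gamma_{m,s}$ be the solution on this manifold with
\[
(\sigma,rE)=(a(1-s),-as)\quad\text{when } r=1 .
\]
We call this point the \emph{exit point}, also after scaling. The solution is ejected from an equilateral triple collision at $t=0$. The line $\sigma=0$ in the manifold consists of homothetic solutions. So for $s<1$ we have $y<\rho$ up to the exit point.

While $\dot x>0$, only binary collisions occur, and we continue through them. Put $v=\lim_{t\to\infty}\dot x$ if $\dot x$ stays positive forever, and $v=0$ otherwise. We say that $\gamma_{m,s}$ \emph{escapes} if $v>0$. In that case $\cE\to\cE_\infty=2(E-\mu v^2)<0$, and $P$ denotes the Kepler period at energy $\cE_\infty$. The partition of energy is measured by
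\[
q(m,s)=\frac{\mu v^2}{\mu v^2-E},
\]
which equals $2\mu v^2/|\cE_\infty|$ on escaping orbits.

\begin{Lm}\label{LmQ}
The orbit $\gamma_{m,0}$ escapes. The function $q$ is continuous on $I\times[0,1]$, with $q(m,0)=1$ and $q(m,1)=0$.
\end{Lm}

\begin{proof}
We use the gradient-like property of the isosceles collision manifold \cite{D}. On a nonhomothetic isosceles solution of zero energy, $\mathsf v=|X|^{1/2}\frac d{dt}|X|$ is strictly increasing. If it stays bounded, the shape converges to an equilateral triangle or to $x=0$.

On $\gamma_{m,0}$ the function $\mathsf v$ starts from $\sqrt{2\Phi_0}$, and the energy relation gives $2|X|U\ge\mathsf v^2$. So the shape can neither return nor converge to the equilateral one. Thus $y<\rho$ forever, $x$ is comparable to $|X|$, and $\mathsf v\to\infty$. It follows that $x/t^{2/3}\to\infty$. Since $x$ is positive and concave, $\dot x>0$.

While $\dot x>0$, the function $\dot x^2$ decreases and $\dot x^2-2M/x$ increases. If $v$ were $0$ on $\gamma_{m,0}$, we would get $\dot x^2\le2M/x$ and $x=O(t^{2/3})$. Hence $\gamma_{m,0}$ escapes. The two monotone functions, together with continuous dependence on bounded time intervals, show that $v$ is upper and lower semicontinuous in $(m,s)$. Finally, $\gamma_{m,1}$ is homothetic with negative energy, so it has $v=0$.
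\end{proof}

\subsection{The variational equation}
Along an isosceles orbit, with $\kappa=3mx^2y^2/\rho^5$, the system \eqref{EqExact} becomes
\begin{equation}\label{EqVar}
\dot h=\kappa(g-\tfrac12\dot yh),\qquad \dot g+\dot\phi=\tfrac12\dot y\dot h-\frac{my}{2\rho^3}h,\qquad \dot\phi=b(\ell-h),\qquad \dot\ell=0 .
\end{equation}
Between collisions we may replace $g$ by $\theta=g-\frac12\dot yh$, and then
\begin{equation}\label{EqVarTheta}
\dot h=\kappa\theta,\qquad \dot\theta=h/y^2+b(h-\ell).
\end{equation}
On an escaping orbit the coefficients of \eqref{EqVar} are $O(t^{-2})$. So solutions have limits at $t=\infty$, and these limits can be prescribed freely.

\begin{Lm}\label{LmA}
Along $\gamma_{m,s}$ there is a solution $A=(g_A,h_A,\phi_A,0)$ of \eqref{EqVar}, analytic in $(m,s)$, with the following properties. The functions $\theta_A,h_A$ are positive up to the exit point, where $\theta_A=1$. The functions $\theta_A$, $\phi_A$ and $h_A/\sqrt r$ tend to $0$ as $t\to0$.
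\end{Lm}

\begin{proof}
Let $\ell=0$ and $\hat h=h/\sqrt r$. In the time $\frac12\log r$ we have $\hat h'=k_1\theta-\hat h$, $\theta'=k_2\hat h$ and $\phi'=-k_3\hat h$. The $k_i$ are positive analytic functions of $(\sigma,w,rE,m)$. The ratios $\xi_1=\hat h/\theta$ and $\xi_2=\phi/\theta$ satisfy
\[
\xi_1'=k_1-\xi_1-k_2\xi_1^2,\qquad \xi_2'=-\xi_1(k_3+k_2\xi_2).
\]
At $\sigma=w=rE=0$ this pair has a hyperbolic sink with $\xi_1>0$. The unstable manifold of the combined five-dimensional system is therefore again an analytic graph over $(\sigma,rE)$. Integrating $\theta'=k_2\xi_1\theta$ on it gives $A$.
\end{proof}

For any solution of \eqref{EqVar}, the Wronskian $gh_A-g_Ah=\theta h_A-\theta_Ah$ has derivative $\ell\dot\phi_A$. We call the solution \emph{admissible} if
\begin{equation}\label{EqAdm}
gh_A-g_Ah=\ell\phi_A .
\end{equation}
Every solution for which $h$ and $\sqrt r\,\theta$ are bounded as $t\to0$ is admissible. An admissible solution is determined by $\ell$ and the values of $\theta,\phi$ at the exit point. If $\phi_A(\infty)\ne0$, there is exactly one admissible solution with given limits of $(g,h,\phi)$.

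\subsection{The transversality condition}

\begin{Def}\label{DefGood}
An ordered pair $(m,\tilde m)\in I^2$ is \emph{good} if there is $s\in(0,1)$ such that
\begin{itemize}
\item[(T1)] $q(\tilde m,s)=\mu\tilde\mu$, and $q(\tilde m,\cdot)$ is injective near $s$,
\end{itemize}
and such that the following hold. Scale $\gamma_O=\gamma_{m,0}$ and $\gamma_I=\gamma_{\tilde m,s}$ to the same value of $\cE_\infty$, and let $A,\tilde A$ be their solutions from Lemma \ref{LmA}.
\begin{itemize}
\item[(T2)] $\phi_A(\infty)\ne0$ and $\tilde\phi_A(\infty)\ne0$.
\item[(T3)] An admissible solution along $\gamma_O$ with $g(\infty)=\tilde g_A(\infty)+\tilde\phi_A(\infty)$ and $h(\infty)=-\tilde h_A(\infty)$ has $\ell\ne0$.
\item[(T4)] Its component $h$ along $\gamma_O$, and $\tilde h_A$ along $\gamma_I$, are nonzero at every binary collision and at $t=\infty$.
\end{itemize}
\end{Def}

The solution in (T3) is unique up to a constant added to $\phi$. The next proposition is proved in Section \ref{STrans}.

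\begin{Prop}\label{PropGood}
The pair $(1,1)$ is good. The pairs in $I^2$ that are not good lie in a countable union of compact sets of measure zero.
\end{Prop}

\section{Proof of Theorem \ref{ThmMain}}\label{SMain}

Let $\mathscr R$ be the set of $(m_1,m_2)$ such that $(m_1,m_2)$ and $(m_2,m_1)$ are both good for one of the intervals $I=[1/k,k]$, $k=2,3,\dots$. By Proposition \ref{PropGood}, this set is residual, has full measure and contains $(1,1)$. Fix masses in $\mathscr R$.

\subsection{The parameters}
The $n$-th encounter of the binary will be with $Q_1$ for odd $n$ and with $Q_2$ for even $n$. Flight $n$ leads from encounter $n$ to encounter $n+1$. When we discuss it, plain letters refer to the first triple and tildes to the second. The flight has eight parameters
\[
\bx=(\lambda,\tilde\lambda,s,\Delta;\ g_\infty,h_\infty,\phi_\infty,\varkappa).
\]
They determine two guiding orbits, each with a solution of \eqref{EqVar}.
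\begin{itemize}
\item $\gamma_O$ is $\gamma_{m,0}$ scaled by $\lambda$, and $S_O$ is the admissible solution with limits $(g_\infty,h_\infty,\phi_\infty)$.
\item $\gamma_I$ is $\gamma_{\tilde m,s}$ scaled by $\tilde\lambda$, and $S_I=\varkappa\tilde A$.
\end{itemize}
Let $v,P,\cE_\infty$ belong to $\gamma_O$ and $\tilde v,\tilde P,\tilde\cE_\infty,\tilde E$ to $\gamma_I$. Put $V=(-2\tilde E/\tilde\nu)^{1/2}$.

We define the \emph{central value} $\bx^*$ by taking $s$ from Definition \ref{DefGood} and requiring
\begin{equation}\label{EqCentral}
\begin{gathered}
\tilde\cE_\infty=\cE_\infty,\qquad \mu vP=\tfrac12,\qquad \Delta=1/\mu,\qquad \phi_\infty=1/(\mu\nu v),\\
\varkappa\tilde\phi_A(\infty)=-\phi_\infty,\qquad g_\infty=\varkappa\big(\tilde g_A(\infty)+\tilde\phi_A(\infty)\big),\qquad h_\infty=-\varkappa\tilde h_A(\infty).
\end{gathered}
\end{equation}
This is possible by (T2), and because $vP$ is proportional to $\lambda$. By (T1), at $\bx^*$ we have
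\begin{equation}\label{EqCentral2}
\tilde P=P,\qquad \tilde v=\mu v,\qquad V=(1-\mu\tilde\mu)v .
\end{equation}
By (T3), the component $\ell$ of $S_O$ is nonzero there.

The parameter $\bx_n$ of flight $n$ ranges over a small compact neighborhood $\cK_n$ of its central value $\bx_n^*$. Both $\cK_n$ and $\bx_n^*$ depend only on the parity of $n$. Define
\[
N_n=2^{n!},\qquad \chi_1=1,\qquad \chi_{n+1}=\Delta(\bx_n)\chi_n,\qquad \eps_n=\chi_n/N_n,\qquad \dt_n=(\chi_nN_n)^{-1/2}.
\]
Here $\chi_n$ will be the distance to the far body at encounter $n$. During flight $n$ the binary will have size of order $\eps_n$, and the deviation from isosceles symmetry will have order $\dt_n$. Since $\chi_n$ grows exponentially,
\begin{equation}\label{EqScales}
\frac{\eps_n}{\eps_{n-1}}\to0,\qquad \chi_n\dt_n\to0,\qquad N_n\dt_n\to\infty,\qquad \frac{\dt_n^\beta}{\dt_{n-1}}\to0\quad\text{for all }\beta>0 .
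\end{equation}
The \emph{units of flight $n$} are obtained by scaling by $1/\eps_n$. We then write $N=N_n$ and $\dt=\dt_n$. In these units an angular momentum $J=1$ becomes $N\dt$.

All asymptotic statements refer to $n\to\infty$ and are uniform in the parameters. For real $u_1,u_2$, the notation $u\approx u_1+i\dt u_2$ means that $\re u=u_1+o(1)$ and $\im u=\dt(u_2+o(1))$.

\subsection{The local and global pieces}
The next two propositions are proved in Sections \ref{SLocal} and \ref{SGlobal}.

\begin{Prop}\label{PropLocal}
For large $n$ there is a collision-free four-body orbit segment $\Gamma_n$ with $H=0$ and $J=1$, whose endpoints depend continuously on $\bx_1,\dots,\bx_n$. It lasts $O(\eps_{n-1}^{3/2})$. On it the triple has size $O(\eps_{n-1})$ and $Y=\chi_n+O(\eps_{n-1})$.

In the units of flight $n$, consider either of the following points, in the coordinates of its own triple:
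\begin{itemize}
\item[(O)] the last point of $\Gamma_n$, with $(\gamma,S)=(\gamma_O,S_O)$ and $(Y_0,Y_1,Y_2)=(1,0,1/\nu)$;
\item[(I)] the first point of $\Gamma_{n+1}$ with velocities reversed, with $(\gamma,S)=(\gamma_I,S_I)$ and $(Y_0,Y_1,Y_2)=(\Delta,-V,-1/(\tilde\nu\Delta))$.
\end{itemize}
There the state of the triple is within $o(1)$ of the exit point of $\gamma$, and
\[
(g,h,\phi,\ell)/\dt=S+o(1),\qquad Y/N\approx Y_0,\qquad \dot Y\approx Y_1+i\dt Y_2 .
\]
\end{Prop}

\begin{Prop}\label{PropGlobal}
Start the regularized flow at time $0$ from the point {\rm(O)} or {\rm(I)}, and start $\gamma$ from its exit point. In this statement $v,P,\cE_\infty$ belong to $\gamma$, and $\phi_S$ is the limit of the component $\phi$ of $S$. For large $n$ the solution exists on $[0,3NP/2]$, and the following hold.
\begin{enumerate}
\item On this interval $(g,h,\phi)/\dt$ differs from the corresponding components of $S$ by $o(1)$.
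\item At time $NT$, uniformly for $T\le3P/2$ bounded away from $0$, we have $\cE=\cE_\infty+o(1)$, $g_0=1+o(1)$, and
\begin{align*}
\dot R&\approx v(1+i\dt\phi_S), & R/N&\approx Tv(1+i\dt\phi_S),\\
\dot Y&\approx Y_1+i\dt Y_2, & Y/N&\approx Y_0+T(Y_1+i\dt Y_2).
\end{align*}
\item The $N$-th local maximum of $y$ occurs at time $N(P+o(1))$. The state at that time depends continuously on the parameters.
\item If $\bx_n-\bx_n^*\to0$, there is no collision on this interval for large $n$.
\end{enumerate}
\end{Prop}

\subsection{The matching equations}
Follow $\Gamma_n$ forward and $\Gamma_{n+1}$ backward, each to the $N$-th maximum of $y$. We want the two resulting states to agree up to a rotation. We compare them through the eight rotation-invariant functions in the table below. Their values up to $o(1)$ come from Proposition \ref{PropGlobal} and \eqref{EqLR}. Velocities refer to forward time, and $\tilde A$ is evaluated at $t=\infty$.
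\[
\renewcommand{\arraystretch}{1.55}
\begin{array}{c|c|c}
\text{function}&\text{from }\Gamma_n&\text{from }\Gamma_{n+1}\\ \hline
\cE&\cE_\infty&\tilde\cE_\infty\\
|\dot{\tilde R}|&\mu v&\tilde v\\
|\tilde R|/N&1-\mu vP&\tilde v\tilde P\\
|\tilde Y|/N&\tilde\mu(1-\mu vP)+vP&\Delta-V\tilde P\\ \hline
\tilde R\times\dot{\tilde R}/(N\dt)&1/\nu-\mu v\phi_\infty&0\\
\tilde R\times\tilde Y/(N^2\dt)&vP(\phi_\infty-P/\nu)&-\tilde v\tilde P\big(\frac{\tilde P}{\tilde\nu\Delta}+\varkappa\tilde\phi_A(\Delta-V\tilde P)\big)\\
h/\dt&h_\infty&-\varkappa\tilde h_A\\
\tilde g/\dt&g_\infty+\phi_\infty-\frac{P(1/\nu-\mu v\phi_\infty)}{1-\mu vP}&\varkappa\tilde g_A
\end{array}
\]

Agreement of these functions is enough. Both states satisfy
\[
\tilde R\cdot\dot{\tilde R}<0,\qquad \tilde R\cdot\tilde Y>0,\qquad \tilde g_0>0,\qquad \tilde Y\cdot\dot{\tilde Y}>0 .
\]
Rotate them so that $\tilde R>0$. The table then determines $\tilde R$, $\dot{\tilde R}$, $\tilde Y$ and $\cE,h,\tilde\ba$. The last three determine the binary, which is at apocenter. Finally, \eqref{EqHJ} determines $\dot{\tilde Y}$.

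Let $\cF(\bx)\in\R^8$ be the second column minus the third.

\begin{Lm}\label{LmMatch}
We have $\cF(\bx^*)=0$, and $\cF$ is a local homeomorphism at $\bx^*$.
\end{Lm}

\begin{proof}
The first four rows involve only $(\lambda,\tilde\lambda,s,\Delta)$. By (T1), we may use $(\cE_\infty,\tilde\cE_\infty,\tilde v,\Delta)$ as continuous local coordinates instead. These rows vanish at $\bx^*$ by \eqref{EqCentral} and \eqref{EqCentral2}. Rows 1, 2 and 4 can be solved for $\tilde\cE_\infty$, $\tilde v$ and $\Delta$ in turn. Row 3 then reads $1-2\mu vP$, where $vP$ is a constant multiple of $1/|\cE_\infty|$. So the Jacobian in these coordinates is nonzero.

The last four rows are affine in $(g_\infty,h_\infty,\phi_\infty,\varkappa)$. By (T2), they can be solved uniquely for $\phi_\infty$, $\varkappa$, $h_\infty$ and $g_\infty$ in turn. Give the first four parameters their central values. Row 5 gives $\phi_\infty=1/(\mu\nu v)$, and then
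\[
\frac P\nu=\frac{\phi_\infty}2,\qquad \frac{P}{\tilde\nu\Delta}=\frac{\tilde\mu\phi_\infty}2,\qquad \Delta-VP=\frac12\Big(\frac1\mu+\tilde\mu\Big).
\]
Row 6 becomes $\frac14(1/\mu+\tilde\mu)(\phi_\infty+\varkappa\tilde\phi_A)=0$. Together with rows 7 and 8, this is the second line of \eqref{EqCentral}.
\end{proof}

\subsection{Completion of the proof}

\emph{1. The fixed point.} By Lemma \ref{LmMatch} we may choose each $\cK_n$ so that $\cF$ maps it homeomorphically onto one small closed ball $\mathbb B\subset\R^8$ centered at $0$. We use $\by_n=\cF(\bx_n)$ as the parameter. The true difference of the eight functions is a continuous map
\[
\cF_n(\by_1,\dots,\by_{n+1})=\by_n+o(1).
\]
Take $n_0$ large and set $\by_n=0$ for $n<n_0$. Then $(\by_n)_{n\ge n_0}\mapsto(\by_n-\cF_n)_{n\ge n_0}$ is a continuous map of $\prod_{n\ge n_0}\mathbb B$ into itself. This set is convex, and it is compact in the product topology. By the Schauder--Tychonoff theorem there is a fixed point.

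At the fixed point $\cF_n=0$ for all $n\ge n_0$. After successive rotations and time shifts, the pieces therefore form one regularized solution.

\emph{2. No collisions.} From $\cF_n=0$ we get $\by_n\to0$, that is, $\bx_n-\bx_n^*\to0$. By Proposition \ref{PropGlobal}(4), all late flights are free of collisions. We start the solution at a late encounter.

\emph{3. Escape in finite time.} In the original units, flight $n$ and encounter $n+1$ together last
\[
O(N_n\eps_n^{3/2})=O(\chi_n^{3/2}N_n^{-1/2}),
\]
which is summable. At encounter $n$, both the triple and the far body are at a distance from the center of mass comparable to $\chi_n$. Hence $\limsup|Q_k|=\infty$ for all four bodies.

\emph{4. The acceleration.} We have $B=\mu R-\tilde mY/(M+\tilde m)$, and likewise for the other triple. By Proposition \ref{PropGlobal}, in the units of flight $n$ the point $B/N$ approaches a uniform motion from $-\tilde m/(M+\tilde m)$ to $M/(M+\tilde m)$. Away from the two ends its velocity converges as well. In the original units, $B$ passes the origin at distance $O(\chi_n\dt_n)=o(1)$. So it visits the unit disc exactly once in each late flight, with speed $(\mu v+o(1))\eps_n^{-1/2}$. The ratio of consecutive speeds tends to infinity by \eqref{EqScales}. \qed

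\section{The local piece}\label{SLocal}

In this section we prove Proposition \ref{PropLocal}. Constants written $C_0$ depend only on $I$. Constants written $C$ may also depend on $a$ and on the sets $\cK_n$.

\subsection{The boundary value problem}
Take $\tilde\lambda,s,\varkappa$ from $\bx_{n-1}$, and $\lambda,S_O$ from $\bx_n$. Let $\ell_O,\theta_O,\phi_O$ be the values of $S_O$ at the exit point. Put
\[
r_-=\tilde\lambda\eps_{n-1},\quad r_+=\lambda\eps_n,\quad \dt_-=\dt_{n-1},\quad \dt_+=\dt_n,\quad c=\frac{\dt_n\sqrt{\eps_n}\,\ell_O}{\sqrt{8\Phi_0}}\ne0 .
\]
Now scale so that $r_-=1$, with $c^2$ scaling as a length. The distance $\chi_n$ becomes a number $\Lambda$ comparable to $N_{n-1}$. Define $T_\pm>0$ by $c^2\cosh^2T_\pm=r_\pm$. Then $e^{-T_+}$ is comparable to $\dt_+$, and $T_->T_+$.

We introduce a new time $\tau\in[-T_-,T_+]$ and a real unknown $\eta$ by
\[
p=|c|\cosh\tau\,(e^{i\psi_0}+i\eta),\qquad e^{i\psi_0}=\tanh\tau+i\sgn(c)\sech\tau .
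\]
Put $\bar r=c^2\cosh^2\tau$ and $u=(\eta,\sigma,w)$. From now on a prime is $d/d\tau$. Since $\re p=|c|\sinh\tau$, the equations \eqref{EqBlowup} take the form
\begin{equation}\label{EqLocal}
\begin{aligned}
\eta'&=-\eta\tanh\tau+f_\eta,&\qquad \sigma'&=w+f_\sigma,\\
w'&=2\mathsf D\sigma-(\cos\psi_0+4i\sin\psi_0)w+f_w,&\qquad \alpha'&=f_\alpha .
\end{aligned}
\end{equation}
Each $f$ is a sum of two terms. The first comes from the three-body problem. It is an analytic function of $(\psi_0,u,\bar rE)$, it is $O(|u|^2+\bar r|E|)$, and it respects the reflection. The second is the tidal force of the far body.

The remaining unknown is $\xi=(\Lambda(E+as),\,Y/\Lambda-1)$, with $|\xi|\le\frac12$. We eliminate $\dot Y$ through \eqref{EqHJ}, choosing $Y\cdot\dot Y>0$. This is a smooth operation with bounded derivatives, because $-E$ is close to $as>0$ and $J/\Lambda\to0$ in the present units. The tidal terms are $O(\bar r^3/\Lambda^3)$ and $\xi'=O(\bar r/\Lambda)$. The same bounds hold for their first derivatives in $(u,\alpha,\xi)$.

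We impose the conditions
\begin{equation}\label{EqBC}
\begin{aligned}
&\re\sigma=a(1-s),\quad \theta=\dt_-\varkappa&&\text{at }\tau=-T_-,\\
&\eta=0,\quad \xi=0&&\text{at }\tau=0,\\
&\re\sigma=a,\quad \theta=\dt_+\theta_O,\quad \phi=\dt_+\phi_O&&\text{at }\tau=T_+ .
\end{aligned}
\end{equation}
The angle $\theta$ is the argument of a real M\"obius function of $\sigma$. So \eqref{EqBC} prescribes $\sigma(\pm T_\pm)$, with imaginary parts $O(\dt_\pm)$. The condition on $\phi$ prescribes $\alpha(T_+)$ as a smooth function of $\eta(T_+)$.

\subsection{Existence}
For a small $\beta\in(0,1)$ depending only on $I$, put
\[
W(\tau)=e^{\beta(\tau-T_+)}+e^{-\beta(\tau+T_-)} .
\]
Then $W\le2$, $\int W\le2/\beta$ and $\bar r\le C_0W$.

\begin{Lm}\label{LmLinear}
Regard $f=(f_\eta,f_\sigma,f_w)$ as a given function of $\tau$. For large $T_\pm$, the equations for $u$ in \eqref{EqLocal} have a unique solution with $\eta(0)=0$ and $\sigma(\pm T_\pm)=\sigma_\pm$. It satisfies
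\[
|u|\le C_0\big(|\sigma_-|+|\sigma_+|+\sup|f|/W\big)W .
\]
\end{Lm}

\begin{proof}
For $\eta$, integrate $(\eta\cosh\tau)'=f_\eta\cosh\tau$. For $(\sigma,w)$ we may assume $c>0$, by reflection. The homogeneous equation is
\begin{equation}\label{EqHom}
(\sigma'\cosh\tau)'+4i\sigma'=2\cosh\tau\,\mathsf D\sigma .
\end{equation}
Its limiting exponents at $\pm\infty$ are the roots of $k^2\pm k=2d_j$, $j=1,2$. At each end two are positive and two are negative, and the stable and unstable planes are graphs over $\sigma$. A solution bounded on $\R$ decays faster than $e^{-|\tau|}$. For such a solution, integration by parts gives
\[
\mathcal Q_\pm:=\int_\R\cosh\tau\,\big|\sigma'+e^{i\psi_0}(2\sigma\pm\bar\sigma)\big|^2d\tau
=\int_\R\Big(\cosh\tau\,(|\sigma'|^2+6\sigma_j^2)+8\sigma_1\sigma_2'\Big)d\tau ,
\]
with $j=1$ for the upper sign and $j=2$ for the lower. Pairing \eqref{EqHom} with $\sigma$ and using $d_1+d_2=3$, we get $d_1\mathcal Q_++d_2\mathcal Q_-=0$. So both squares vanish, and subtracting the two resulting equations gives $\sigma=0$.

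We now use a standard fact \cite{C}. Suppose a linear system has hyperbolic limits of equal index at $\pm\infty$ and no nonzero bounded solution. Then it has an exponential dichotomy on $\R$, whose projections tend to the spectral ones at both ends. The constants are uniform for $m\in I$ by compactness.

Take $\beta$ below the rate of the dichotomy. Its Green function gives a particular solution bounded by $C_0W\sup|f|/W$. To meet the boundary conditions, add a homogeneous solution from the stable plane at $-T_-$ and one from the unstable plane at $T_+$. These planes are uniformly graphs over $\sigma$, and each correction is exponentially small at the opposite end. So the corrections exist, are unique, and obey the stated bound.
\end{proof}

Consider continuous $(u,\alpha,\xi)$ with $|u|\le KaW$ and $|\xi|\le\frac12$, in the norm $\sup(|u|/W+|\alpha|+|\xi|)$. Insert them into the terms $f$ and into the equation for $\xi$. Solve for a new $u$ by Lemma \ref{LmLinear}. Then integrate for new $\xi$ and $\alpha$, using \eqref{EqBC} and the new value of $\eta(T_+)$.

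The new $u$ is bounded by $C_0(a+K^2a^2+o(1))W$, and the new $\xi$ is $o(1)$. The map has Lipschitz constant at most $C_0Ka+o(1)$. Choose $K$ large, then $a$ small, then $n$ large. The map is a contraction, and its fixed point is the segment $\Gamma_n$.

After a linear reparametrization of $[-T_-,0]$ and $[0,T_+]$, the contraction depends continuously on the parameters, and so does $\Gamma_n$. There is no collision, since $p\ne0$ and $\sigma$ is small. The bounds on size, duration and $Y$ hold because $r$ is comparable to $\bar r$ and $dt$ to $\bar r^{3/2}d\tau$.

\subsection{The deviation from symmetry}
Let $u_o=(\eta,\im\sigma,\im w)$. On the half $\pm\tau\ge0$ put
\[
W_o(\tau)=e^{-|\tau|}+\dt_\pm e^{\beta(|\tau|-T_\pm)} .
\]

\begin{Lm}\label{LmOdd}
We have $|u_o|\le CW_o$ and $|\alpha|\le C(\dt_+^\beta+W_o)$.
\end{Lm}

\begin{proof}
We estimate $u_o$ for $\tau\ge0$; the other half is the same after reversing $\tau$. Let $\Theta=\max|u_o|/W_o$ on this half. By the reflection symmetry, the three-body parts of $f_\eta,\im f_\sigma,\im f_w,f_\alpha$ vanish when $u_o=0$ and $\sin\psi_0=0$. So they are at most $C_0aW(|u_o|+\sech\tau)$. The tidal parts are at most $CN_n^{-3}e^{6(\tau-T_+)}$. Hence these four terms are bounded by
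\[
(C_0a\Theta+C)\,WW_o .
\]
Since $e^\tau W_o$ increases and $\int W\le2/\beta$, integration gives $|\eta|\le(C_0a\Theta+C)W_o$.

The pair $(\sigma_2,w_2)=(\im\sigma,\im w)$ solves $\sigma_2'=w_2$, $w_2'=2d_2\sigma_2-w_2$, up to errors $(C_0a\Theta+C)W_o$. One eigenvalue of this system is less than $-1$, and the other exceeds $\beta$ if $\beta$ is small. Integrate the stable component forward from $0$, where it is bounded. Then integrate the unstable component backward from $T_+$, where $\sigma_2=O(\dt_+)$. Both are at most $(C_0a\Theta+C)W_o$. Thus $\Theta\le C_0a\Theta+C$, which bounds $\Theta$ for small $a$.

It follows that $|\alpha(T_+)|\le C\dt_+$, and that $|\alpha'|\le CWW_o$ on both halves. The bound on $\alpha$ follows by integration, because $\int We^{-|\tau|}d\tau\le Ce^{-\beta T_+}\le C\dt_+^\beta$.
\end{proof}

\subsection{The limit at the endpoints}
By compactness it suffices to consider subsequences along which the parity of $n$ is fixed and the parameters converge. Consider one half of $\Gamma_n$ in the units of the adjacent flight, reversing time on the first half. Regard it as a function of $|\tau|-T_\pm\le0$.

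A subsequence converges locally uniformly on $(-\infty,0]$. By Lemma \ref{LmOdd}, the limit is an isosceles three-body solution. It has $|(\sigma,w)|\le2Ka$ throughout, so it lies on the local unstable manifold. By \eqref{EqBC} and $r_+/r_-\to0$, it is $\gamma_O$ on the second half and $\gamma_I$ on the first.

At $\tau=0$ we have $p=ic$, $u\to0$ and $rE\to0$. So $\ell=2\im(\bar X\cdot\dot X)=\sqrt{8\Phi_0}\,c\,(1+o(1))$ there. Along either half, the far body changes $\ell$ by $O(N^{-3})$ in the units of the adjacent flight. Hence $\ell/\dt_+\to\ell_O$ on the second half, and $\ell/\dt_-\to0$ on the first.

The functions $\theta$, $h/\sqrt r$ and $\phi-\alpha$ are smooth in $(\psi,\sigma,w,rE)$ and odd under the reflection. By Lemma \ref{LmOdd} they are $O(W_o)$, with angles taken modulo $2\pi$. So by \eqref{EqExact}, a subsequence of $(g,h,\phi,\ell)/\dt_\pm$ converges to a solution of \eqref{EqVar}.

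On the second half, $W_o/\dt_+\le Cr^{-1/2}$. The limit therefore has $h$ and $\sqrt r\,\theta$ bounded, so it is admissible. By \eqref{EqBC} it is $S_O$.

On the first half, $e^{-T_-}+\dt_+^\beta=o(\dt_-)$ by \eqref{EqScales}. So in the limit $\theta$, $h/\sqrt r$ and $\phi$ are $O(r^{\beta/2})$. The limit is admissible, with $\ell=0$ and with $\phi\to0$ at the collision. It is thus a multiple of the solution in Lemma \ref{LmA}, and by \eqref{EqBC} the multiple is $\varkappa$.

Finally, $Y$ is real and positive at $\tau=0$. There the stated values of $Y$ and $\dot Y$ follow from \eqref{EqHJ} with $H=0$ and $J=N\dt$. Each half lasts a bounded time, during which $\ddot Y=O(N^{-2})$, so these values persist to the endpoint. This proves Proposition \ref{PropLocal}. \qed

\section{The global piece}\label{SGlobal}

In this section we prove Proposition \ref{PropGlobal}. As before, we may assume that the parameters converge.

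\emph{Step 1, positions and energy.} On every bounded time interval the regularized orbit of the triple converges to $\gamma$, since the far body is at a distance of order $N$. Fix a large $t_0$. Suppose that from $t_0$ up to some time $t\le3NP/2$ we have $2\cE_\infty\le\cE\le\cE_\infty/2$ and $vt/2\le x\le2vt$, and that the far body is at least $N/10$ away from the others. Then $y$ and $y|\dot z|^2$ are bounded, and
\[
\ddot R=O(t^{-2}),\qquad \ddot Y=O(N^{-2}),\qquad F=O(yt^{-3}),\qquad \dot\cE=O(t^{-3}).
\]
So $\dot R$ and $\cE$ change by $O(1/t_0)$, and $\dot Y$ changes by $O(1/N)=o(\dt)$.

Consider the limiting uniform motion at the central parameter. By \eqref{EqCentral} and \eqref{EqCentral2}, the distance from the far body to $B$ at time $NT$ is $NY_0(1-T/(2P))\ge N/4$, in both cases (O) and (I). The body $Q_j$ is farther away still. Hence our assumptions persist up to time $3NP/2$, provided $\cK_n$ is small and $t_0,n$ are large. Letting $n\to\infty$ and then $t_0\to\infty$ gives the claims of (2) on $\cE$, $Y$, $\dot Y$, and on the real parts of $R$ and $\dot R$.

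\emph{Step 2, the deviation from symmetry.} The far body contributes $O(yN^{-3})$ to $\ddot z$ and $O((1+t)N^{-3})$ to $\ddot R$. Thus
\[
\ell(t)-\ell(0)=O\big((1+t)^3N^{-3}\big).
\]
It follows that $(g,h,\phi)$ satisfies \eqref{EqExact}, with $\ell$ frozen at $\ell(0)$, up to errors $O(N^{-2})$. The integral of these errors is $O(1/N)=o(\dt)$.

The coefficients of \eqref{EqExact} are $O((1+t)^{-2})$. They converge to those of \eqref{EqVar} at every time that is not a collision time of $\gamma$, and hence in $L^1$. Gronwall's inequality gives (1). The identity $|\ba|^2=1+\frac12\cE h^2$ and continuity then give $g_0\to1$.

For $t$ comparable to $N$ we have $x\dot\phi=(\ell-h)/(4\mu x)=O(1/N)$. Since $R=xe^{i\phi}$ and $\dot R=(\dot x+ix\dot\phi)e^{i\phi}$, the rest of (2) follows.

\emph{Step 3, counting oscillations.} In the regularized time, $z\cdot\dot z$ has derivative $2+2\cE y+y\,z\cdot F$. On $\gamma$, all zeros of $z\cdot\dot z$ are simple: the derivative is $2$ at a collision, and $y^2\ddot y<0$ at any other zero. The exit point is not a zero.

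For $t\ge t_0$, both $h$ and $F$ are small. At a zero, $y$ is then close to $0$ or to $2/|\cE|$, and the derivative is close to $2$ or $-2$. So all zeros on our orbit are simple, and the $N$-th maximum of $y$ varies continuously.

By continuous dependence for the regularized Kepler problem, the time between consecutive maxima after $t_0$ is arbitrarily close to $P$ when $t_0$ and $n$ are large. The number of maxima before $t_0$ is bounded. This gives (3).

\emph{Step 4, collisions.} Only $Q_3$ and $Q_4$ can collide, and only when $h=0$. Suppose the limiting parameter is central. By (T4), the component $h$ of $S$ is bounded away from zero for large $t$ and near each of the finitely many earlier collisions of $\gamma$. By (1), the same holds for $h/\dt$. At the remaining times $y$ is bounded away from zero, because the orbit converges to $\gamma$. This gives (4). \qed

\section{The transversality condition}\label{STrans}

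In this section we prove Proposition \ref{PropGood}. We need two lemmas, which are proved in Appendices \ref{SEqual} and \ref{SAnalytic}.

\begin{Lm}\label{LmEqual}
On every escaping orbit $\gamma_{1,s}$ we have $h_A>0$ on $(0,\infty]$ and $g_A(\infty)+\phi_A(\infty)>0$.
\end{Lm}

\begin{Lm}\label{LmAnalytic}
On the set where $q(m,s)>0$, the speed $v$ is analytic in $(m,s)$. So is the linear map that sends the exit value of a solution of \eqref{EqVar} to its limit.
\end{Lm}

\begin{proof}[Proof of Proposition \ref{PropGood}]
\emph{Step 1, equal masses.} Let $m=\tilde m=1$, and take any $s$ with $q(1,s)>0$. By Lemma \ref{LmEqual}, $\phi_A=-\int_0^tbh_A$ is negative on $(0,\infty]$, and so is $\tilde\phi_A$. This gives (T2). It also shows that $g_A(\infty)>0$.

The solution in (T3) has $g(\infty)>0>h(\infty)$. So \eqref{EqAdm} gives $\ell\phi_A(\infty)>0$, and $\ell<0$. By \eqref{EqVarTheta} and \eqref{EqAdm},
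\[
\frac d{dt}\frac h{h_A}=\frac{\kappa\,\ell\phi_A}{h_A^2}\ge0 .
\]
Since $h(\infty)<0$, we get $h<0$ everywhere. Thus (T3) and (T4) hold.

By Lemmas \ref{LmQ} and \ref{LmAnalytic}, the function $q(1,\cdot)$ goes from $1$ to $0$ and is analytic until it first vanishes. So $q(1,\cdot)-\frac19$ has a zero of odd order. There (T1) holds, and $(1,1)$ is good.

\emph{Step 2, a connected family.} The map $\Pi(\tilde m,s)=(\tilde m,q(\tilde m,s))$ sends the rectangle $I\times[0,1]$ to itself. By Lemma \ref{LmQ}, its linear homotopy to $(\tilde m,1-s)$ preserves the boundary. So $\Pi$ has degree $-1$ over interior points.

The set $O=\{(\tilde m,\mu\tilde\mu):m,\tilde m\in\operatorname{int}I\}$ is open and connected. Each component of $\Pi^{-1}(O)$ has a constant degree over $O$, and these degrees add up to $-1$. So some component $\mathcal C$ maps onto $O$. Defining $m$ by $\mu=q/\tilde\mu$, we obtain an analytic surjection
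\[
\mathcal C\to(\operatorname{int}I)^2,\qquad (\tilde m,s)\mapsto(m,\tilde m).
\]

\emph{Step 3, generic masses.} Multiply the solution in (T3) by $\phi_A(\infty)$. By \eqref{EqAdm} and Lemmas \ref{LmA} and \ref{LmAnalytic}, it then extends analytically to all of $\mathcal C$. For each $k$, the $k$-th binary collision also varies analytically, because it is a simple zero of $y\dot y$ in regularized time.

So (T2)--(T4) say that countably many analytic functions on $\mathcal C$ are nonzero. By Step 1, none of them vanishes at a preimage of $(1,1)$. Condition (T1) holds wherever $\partial_sq\ne0$, and $\partial_sq$ is not identically zero because $\Pi(\mathcal C)=O$.

Since $\mathcal C$ is connected, the zero set of each of these functions is a countable union of compact null sets. The same is true of its image in $I^2$. Every interior pair outside these images is good.
\end{proof}

\appendix

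\section{The estimate for equal masses}\label{SEqual}

We prove Lemma \ref{LmEqual}. Here $m=1$, $M=3$ and $b=3/(4x^2)$. We drop the subscript $A$ and put $G=g+\phi$ and $k=y/x$. Since $y$ is bounded and $\ddot y\le-2/y^2$, it has a first maximum, at a time $t_1$. Let $x_1=x(t_1)$.

\emph{Step 1, the distance at the first maximum.} Define
\[
\Psi(k)=\frac1k-\frac4{\sqrt{1+k^2/4}}+\frac{3\sqrt3}2 .
\]
This function decreases on $(0,2/\sqrt3]$ and vanishes at the equilateral value $2/\sqrt3$. By \eqref{EqIso}, $\Omega=x\dot y-y\dot x=x^2\dot k$ satisfies $\dot\Omega=2\Psi'(k)/x$. Also $\Omega\to0$ as $t\to0$, and $k<2/\sqrt3$ for small $t>0$. So $k$ decreases on $(0,t_1]$. Since $\frac d{dt}\Omega^2=4x\frac d{dt}\Psi(k)$ and $x$ increases, we get $\Omega^2\le4x\Psi(k)$. At $t_1$ this reads
\begin{equation}\label{EqK}
k^2x\dot x^2\le4\Psi(k).
\end{equation}

The function $\hat\cE=\cE+4(1/x-1/\rho)\ge\cE$ is nonincreasing, since its derivative is $4\dot x(x/\rho^3-1/x^2)$. At $t_1$,
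\begin{equation}\label{EqX}
-\tfrac12x\hat\cE=\frac1k-2+\frac2{\sqrt{1+k^2/4}}\ge\frac{3\sqrt3}2-2>0.59 .
\end{equation}
Scale so that $\hat\cE(t_1)=-2$. Then the left side of \eqref{EqX} is $x_1$. For $t\ge t_1$ we have $\cE\le-2$, and hence
\begin{equation}\label{EqAfter}
y\le1,\qquad y^2\dot y^2\le4y(1-y),\qquad \dot x^2\ge\int_x^\infty\frac{6\xi\,d\xi}{(\xi^2+1/4)^{3/2}}=\frac6{\sqrt{x^2+1/4}} .
\end{equation}
Since $x_1>0.59$, this gives $x\dot x^2>9/2$ at $t_1$. So \eqref{EqK} yields $\frac98k^2\le\Psi(k)$. Now $\Psi(5/8)<0.39<\frac98(5/8)^2$, so $k(t_1)<5/8$. Returning to \eqref{EqX}, we find $x_1>3/2$.

\emph{Step 2, before the maximum.} By \eqref{EqVarTheta}, $\theta$ and $h$ are positive on $(0,t_1]$. There $by^2=\frac34k^2\le1$, so $-\dot\phi=bh\le\frac12\dot\theta$. Also
\[
\kappa y=\frac{3k^3}{(1+k^2/4)^{5/2}}\le\frac98\sqrt3\,k\le\frac98(1+by^2).
\]
Since $y\le1$, this gives $h\dot h\le\frac98\theta\dot\theta$. All of $\theta,h,\phi$ vanish at $t=0$. Normalize the solution by $\theta(t_1)=1$. Then at $t_1$
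\[
g=1,\qquad 0<h\le\sqrt{9/8}<1.1,\qquad G\ge\tfrac12 .
\]

\emph{Step 3, after the maximum.} By \eqref{EqVar},
\[
\dot h=\kappa g-\tfrac12\kappa\dot yh,\qquad \dot G=\tfrac12\kappa\dot yg-\Big(\frac{\kappa\dot y^2}4+\frac y{2\rho^3}\Big)h,\qquad \dot g=\dot G+bh .
\]
We have $\kappa\le3y^2/x^3$. With \eqref{EqAfter}, this gives
\[
x^3\kappa\le3,\qquad \tfrac12x^3\kappa|\dot y|\le3\sqrt{y^3(1-y)}\le1,\qquad x^3\Big(\frac{\kappa\dot y^2}4+\frac y{2\rho^3}\Big)\le\tfrac72y-3y^2\le\tfrac{49}{48}.
\]
Use the variable $\xi=(x_1/x)^{1/2}$, which decreases from $1$ to $0$. Since $x\ge3/2$, we have $x\dot x^2\ge18/\sqrt{10}$. Therefore
\[
x^{-3}dt\le0.46\,\xi^2|d\xi|,\qquad b\,dt\le0.52\,|d\xi| .
\]
As long as $h$ and $G$ are positive, we have $\phi<0$ and $g>0$, and
\[
-\frac{dg}{d\xi}\le0.46\,\xi^2g+0.52\,h,\qquad -0.46\,\xi^2h\le-\frac{dh}{d\xi}\le0.46\,\xi^2(3g+h).
\]
The lower bound keeps $h$ above a positive constant. The upper bounds form a cooperative system with supersolution $(g,h)=(3-2\xi)(1,\,1.1)$. Indeed, $\xi^2(3-2\xi)\le\min(1,\frac98\xi)$, so the two right-hand sides are at most $1.716<2$ and $1.886<2.2$. Consequently
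\[
G\ge\frac12-0.46\Big(1+1.1\cdot\frac{49}{48}\Big)\int_0^1\xi^2(3-2\xi)\,d\xi>0.01,
\]
since the integral equals $\frac12$. So $h$ and $G$ stay above positive constants for all $t\ge t_1$. \qed

\section{A lemma on analytic dependence at infinity}\label{SAnalytic}

\begin{Lm}\label{LmRay}
Consider a system on $\mathbb T\times\R^d$ of the form
\[
\frac{d\vartheta}{d\xi}=\omega(\bu)+\xi^{-2}f_0(\vartheta,\bu,1/\xi),\qquad \frac{d\bu}{d\xi}=\xi^{-2}f(\vartheta,\bu,1/\xi).
\]
Suppose that $\omega,f_0,f$ are analytic near $\mathbb T\times\{\bc_*\}\times\{0\}$ and that $\omega(\bc_*)>0$. Then for all large $\xi_1$, and for $\bu(\xi_1)$ in a fixed neighborhood of $\bc_*$, the limit $\bu(\infty)$ is an analytic function of $(\vartheta(\xi_1),\bu(\xi_1))$.
\end{Lm}

\begin{proof}
Let $\xi$ range over the sector $|\arg(\xi-\xi_0)|<\pi/4$, with $\xi_0$ large. Let $\bc$ range over a small complex ball about $\bc_*$. For small $\varrho>0$, the series $\bp=\sum_k\bp_k(\xi,\bc)e^{ik\vartheta}$ with holomorphic coefficients and finite norm $\|\bp\|=\sum_ke^{\varrho|k|}\sup|\bp_k|$ form a Banach algebra, taken componentwise. Given $\bp$, define $\bw$ by
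\[
\bw_k(\xi,\bc)=-\int e^{ik\omega(\bc)\zeta}\,\frac{\bp_k(\xi+\zeta,\bc)}{(\xi+\zeta)^2}\,d\zeta ,
\]
where the integral runs from $0$ to $\infty$ along the ray $\arg\zeta=\frac\pi4\sgn k$. Then $(\partial_\xi+\omega(\bc)\partial_\vartheta)\bw=\xi^{-2}\bp$. On the ray, $|\xi+\zeta|^2\ge|\xi|^2+|\zeta|^2$, and the exponential is at most $e^{-|k\zeta|/C}$ in modulus. Hence
\[
\|\xi\bw\|+\|\xi^2\partial_\vartheta\bw\|\le C\|\bp\| .
\]

The graph $\bu=\bc+\bw$ is invariant exactly when
\[
\bp=f-\big(\omega(\bc+\bw)-\omega(\bc)+\xi^{-2}f_0\big)\,\xi^2\partial_\vartheta\bw ,
\]
with $f$ and $f_0$ evaluated on the graph. On any fixed ball, the right side is $f(\vartheta,\bc,1/\xi)+O(1/\xi_0)$ and has Lipschitz constant $O(1/\xi_0)$. So the equation has a solution when $\xi_0$ is large.

Since $\bw=O(1/\xi)$, Cauchy's estimates allow us to solve $\bu=\bc+\bw$ analytically for $\bc$. By invariance, $\bc$ is constant along each solution. It therefore equals $\bu(\infty)$.
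\end{proof}

\begin{proof}[Proof of Lemma \ref{LmAnalytic}]
For large $x$ on an escaping orbit, put $L=-1/\cE$ and $\mathsf w=y\dot y$. Define an angle $\vartheta$ by
\[
y=L(1-\cos\vartheta),\qquad \mathsf w=\sqrt{2L}\sin\vartheta .
\]
In the regularized time, \eqref{EqIso} reads
\[
y'=\mathsf w,\quad \mathsf w'=2-\frac{2y}L-\frac{my^3}{\rho^3},\quad \cE'=-\frac{my\mathsf w}{\rho^3},\quad x'=y\dot x,\quad (\dot x)'=-\frac{Mxy}{\rho^3}.
\]
Let $\xi=x+\frac12L\dot x\,\mathsf w$. Then $\xi'=L\dot x+O(\xi^{-2})$ and $\vartheta'=\sqrt{2/L}+O(\xi^{-3})$. The remainders are analytic in $(\vartheta,L,\dot x,m,1/\xi)$. After multiplication by $y$, the coefficients of \eqref{EqVar} are also analytic in these variables, and they are $O(\xi^{-2})$.

So Lemma \ref{LmRay} applies with
\[
\bu=(L,\dot x,m,g,h,\phi,\ell),\qquad \omega=\sqrt2\,L^{-3/2}/\dot x .
\]
The exit point is analytic in $(m,s)$, and so is the regularized flow from it to the transversal section $\xi=\xi_1$. The lemma follows.
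\end{proof}

\begin{thebibliography}{MoMo}

\bibitem[B]{B} I. Baldom\'a, \emph{The inner equation for one and a half degrees of freedom rapidly forced Hamiltonian systems}, Nonlinearity 19 (2006), 1415--1445.

\bibitem[C]{C} W. A. Coppel, \emph{Dichotomies in Stability Theory}, Lecture Notes in Math. 629, Springer, 1978.

\bibitem[D]{D} R. L. Devaney, \emph{Triple collision in the planar isosceles three-body problem}, Invent. Math. 60 (1980), 249--267.

\bibitem[G]{G} J. L. Gerver, \emph{The existence of pseudocollisions in the plane}, J. Differential Equations 89 (1991), 1--68.

\bibitem[GHX]{GHX} J. Gerver, G. Huang and J. Xue, \emph{A new mechanism for noncollision singularities}, arXiv:2202.08534.

\bibitem[LC]{LC} T. Levi-Civita, \emph{Sur la r\'egularisation du probl\`eme des trois corps}, Acta Math. 42 (1920), 99--144.

\bibitem[MM]{MM} J. N. Mather and R. McGehee, \emph{Solutions of the collinear four body problem which become unbounded in finite time}, Lecture Notes in Phys. 38, Springer, 1975, 573--597.

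\bibitem[Mc]{Mc} R. McGehee, \emph{Triple collision in the collinear three-body problem}, Invent. Math. 27 (1974), 191--227.

\bibitem[Mo1]{Mo1} R. Moeckel, \emph{Chaotic dynamics near triple collision}, Arch. Rational Mech. Anal. 107 (1989), 37--69.

\bibitem[Mo2]{Mo2} R. Moeckel, \emph{Scattering in the positive energy isosceles three-body problem}, arXiv:2602.17506.

\bibitem[MoMo]{MoMo} R. Moeckel and R. Montgomery, \emph{Realizing all reduced syzygy sequences in the planar three-body problem}, Nonlinearity 28 (2015), 1919--1935.

\bibitem[Sh]{Sh} L. P. Shilnikov, \emph{On a Poincar\'e--Birkhoff problem}, Math. USSR Sb. 3 (1967), 353--371.

\bibitem[SM]{SM} C. Sim\'o and R. Mart\'{\i}nez, \emph{Qualitative study of the planar isosceles three-body problem}, Celestial Mech. 41 (1988), 179--251.

\bibitem[V]{V} A. Venturelli, \emph{Une caract\'erisation variationnelle des solutions de Lagrange du probl\`eme plan des trois corps}, C. R. Acad. Sci. Paris S\'er. I 332 (2001), 641--644.

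\bibitem[W]{W} J. Waldvogel, \emph{The three-body problem near triple collision}, Celestial Mech. 14 (1976), 287--300.

\bibitem[Xi]{Xi} Z. Xia, \emph{The existence of noncollision singularities in Newtonian systems}, Ann. of Math. 135 (1992), 411--468.

\bibitem[X]{X} J. Xue, \emph{Non-collision singularities in a planar 4-body problem}, Acta Math. 224 (2020), 253--388.

\end{thebibliography}

\end{document}
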